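\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\calC}{\mathcal{C}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\depth}{\mathrm{depth}}
\newcommand{\vc}{\mathrm{vc}}
\newcommand{\sd}{\mathbin{\triangle}}

\title{Fitting Characters by Trees:\\ Constant-Factor Approximations for Homoplasy and for Flips}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\thispagestyle{empty}

\begin{abstract}
We study numerical taxonomy on its raw data: a table saying which of $n$ species have which of $m$ binary characters. A tree explains the table perfectly if every character changes on just one edge. There are two classical measures of the error of a tree. The \emph{homoplasy}, which is what maximum parsimony minimizes, counts the changes beyond one per character. The number of \emph{flips} counts the entries that must be corrected to make the fit perfect. We give deterministic polynomial time algorithms that minimize the homoplasy within a factor $20$ and the number of flips within a factor $78$. Both problems are APX-hard.

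The first result says that if the shortest Steiner tree of a point set spanning the $m$-cube has length $m+q$, then we can find one of length at most $m+20q$. The best previous bound in terms of $q$ was $m+O(q^2)$, by Awasthi, Blum, Morgenstern and Sheffet [2012]. For flips we know of no earlier constant factor, and our guarantee holds for each character separately. It implies the theorem of Cohen-Addad, Das, Kipouridis, Parotsidis and Thorup [2021] that distances can be fitted by tree metrics within a constant factor of the least total error.
\end{abstract}

\clearpage
\pagenumbering{arabic}

\section{Introduction}\label{sec:intro}

What a taxonomist observes is whether a species has a backbone, or which of two nucleotides it carries at some site. The numerical taxonomy of Sokal and Sneath \cite{SS63} therefore begins with a table of species against \emph{characters}. Two traditions grew out of it in the 1960s. One condenses the table into pairwise distances and fits a tree metric to them \cite{CE67}. The other fits the tree to the table itself \cite{CS65,KF69,Fitch71}.

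For the first tradition, Cohen-Addad, Das, Kipouridis, Parotsidis and Thorup \cite{CDKPT} proved that the total error can be minimized within a constant factor. The value of such a guarantee is that it is relative to the \emph{error}: data that nearly fit a tree are given a tree that nearly fits them, however large the data set is. In this paper we obtain guarantees of this kind for the second tradition.

In the ideal case each character arises once and is inherited by all descendants. The tree is then called a \emph{perfect phylogeny}, and it can be found in linear time \cite{Gus91}. Real tables depart from the ideal for two reasons. A character may change more than once, and an entry may be recorded wrongly. Each reason leads to a measure of error, and we treat both.

\paragraph{Other applications}
The same problems appear when trees are built from SNP haplotypes \cite{BDHRSS06}, when the history of a tumor is inferred from noisy single-cell genotypes \cite{JKB16}, and when several trees are combined by treating their clusters as characters \cite{CEFS06}. In combinatorial terms, the first problem asks how much longer a Steiner tree in the hypercube must be than its trivial lower bound. The second asks for the laminar family closest to a given family of sets.

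\subsection{Tree fitting for characters}

Let $S$ be a set of $n$ species and $\calC$ a set of $m$ characters. Character $c$ is given by the set $S_c\subseteq S$ of species that have it and by a rational weight $w_c>0$. We write $w(X)=\sum_{c\in X}w_c$.

Let $T$ be a tree with leaf set $S$. The \emph{parsimony length} $\ell_T(c)$ is the least number of edges with differently colored ends, over all $2$-colorings of the nodes that extend the coloring $(S_c,S\setminus S_c)$ of the leaves.\smallskip

\noindent{\bf Problem:} Minimum Homoplasy\\
\noindent{\bf Input:} Weighted characters with $\emptyset\ne S_c\ne S$.\\
\noindent{\bf Desired output:} A tree $T$ with leaf set $S$ minimizing $\sum_c w_c(\ell_T(c)-1)$.\smallskip

The optimal trees are exactly the maximum parsimony trees. The problem is also known as near-perfect phylogeny.

Now let $T$ be rooted. Its \emph{clades} are the sets of leaves below its nodes, together with the empty set. For $A\subseteq S$, let $e_T(A)$ be the minimum of $|A\sd L|$ over the clades $L$ of $T$, where $\triangle$ is the symmetric difference.\smallskip

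\noindent{\bf Problem:} Minimum Flips\\
\noindent{\bf Input:} Weighted characters.\\
\noindent{\bf Desired output:} A rooted tree $T$ with leaf set $S$ minimizing $\sum_c w_c\,e_T(S_c)$.

\subsection{Our results}

\begin{theorem}\label{thm:hom}
Minimum Homoplasy can be approximated within a factor $20$ in deterministic polynomial time.
\end{theorem}

The theorem extends to real-valued characters (Wagner parsimony). There it says that in any dimension, the excess of a rectilinear Steiner tree over the sum of the side lengths of the bounding box can be minimized within a factor $20$ (Corollary~\ref{cor:wagner}).

\begin{theorem}\label{thm:flip}
Minimum Flips can be approximated within a factor $78$ in deterministic polynomial time. Moreover, given a budget $b_c\ge0$ for each character, we can in deterministic polynomial time either find a tree $T$ with $e_T(S_c)\le 78\,b_c$ for all $c$, or conclude that no tree $T$ has $e_T(S_c)\le b_c$ for all $c$.
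\end{theorem}

In particular the largest error of a character can also be minimized within a factor $78$. Both problems are APX-hard (Section~\ref{sec:apx}), so neither has an approximation scheme unless $\mathrm{P}=\mathrm{NP}$. We have not optimized the constants.

Fitting characters includes fitting distances: in Section~\ref{sec:hcc} we derive the main theorem of \cite{CDKPT} from Theorem~\ref{thm:flip}.

\subsection{History of fitting characters}

Maximum parsimony for binary characters is the Steiner tree problem in the hypercube, and it is NP-hard \cite{FG82}. Take unit weights and write the optimal length as $m+q$, so that $q$ is the least homoplasy. General Steiner tree algorithms apply \cite{ACPR10} and approximate the length within $\ln4+\varepsilon$ \cite{BGRS13}. This allows a homoplasy of about $0.39\,m$ even when $q=1$, so it says little about data that are close to a tree.

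For such data there is a separate line of work. Fern\'andez-Baca and Lagergren \cite{FL03} gave an exact algorithm that is polynomial for fixed $q$ and a fixed number of states. Blelloch et al.\ \cite{BDHRSS06} showed that the binary case is fixed-parameter tractable in $q$. Awasthi, Blum, Morgenstern and Sheffet \cite{ABMS12} then found a tree of length $m+O(q^2)$ in polynomial time. This is an $O(q)$-approximation for the homoplasy, and a $(1+o(1))$-approximation for the length when $q=o(\sqrt m)$. To our knowledge it has not been improved. Theorem~\ref{thm:hom} makes the loss linear, and so approximates the length within $1+o(1)$ whenever $q=o(m)$.

Minimum Flips was introduced by Chen, Eulenstein, Fern\'andez-Baca and Sanderson \cite{CEFS06}. They proved it NP-hard and fixed-parameter tractable, and gave approximation algorithms for special cases. Later work produced faster parameterized algorithms \cite{BBT12} and a cubic kernel \cite{KU14}. We are not aware of an earlier constant factor for general tables. Table~\ref{tab} summarizes the situation.

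\begin{table}[t]
\centering
\begin{tabular}{|l|l|c|c|}\hline
Data & Error & Previously & This paper\\\hline
Characters & homoplasy & $O(\OPT)$ \cite{ABMS12} & $20$\\
Characters & flips & special cases \cite{CEFS06} & $78$\\
Distances & $L_1$ & $O(1)$ \cite{CDKPT,AKLL25} & $O(1)$, from flips\\\hline
\end{tabular}
\caption{Approximation factors for the error of a tree.}\label{tab}
\end{table}

Some restriction on the data is unavoidable. With an unbounded number of unordered states, it is NP-complete to decide whether the homoplasy is zero \cite{BFW92,Steel92}. If entries may be missing, the number of flips cannot be approximated within any constant unless $\mathrm P=\mathrm{NP}$ \cite{BBNT11}.

\subsection{Other related work}

\paragraph{Distances.}
Agarwala et al.\ \cite{ABFPT99} reduced the fitting of tree metrics to the fitting of ultrametrics. Ailon and Charikar \cite{AC11} approximated the $L_1$ error within $O(\log n\log\log n)$, and \cite{CDKPT} reached a constant. An, Kao, Lee and Lee \cite{AKLL25} reduced that constant to less than $26$ for ultrametrics, which is better than what our reduction gives. For the number of altered distances, see \cite{CFLM22,CG24} for approximation algorithms and \cite{FGM26} for parameterized ones.

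\paragraph{Quartets.}
A third kind of input consists of small trees on four species. Approximation schemes for maximizing the agreement with them are given in \cite{JKL01,ACLM26}.

\subsection{Techniques}

Figure~\ref{fig:roadmap} lists the bounds that we prove. Two sets \emph{cross} if they intersect and neither contains the other. A family with no crossing pair is \emph{laminar}.

\begin{figure}[t]
\begin{align}
\text{Homoplasy}&\le 20\tag{A}\label{eq:A}\\
\text{Flips}&\le 6\cdot 13\tag{B}\label{eq:B}\\
\text{HierCorrClust}&\le 3\cdot\text{Flips}+4\tag{C}\label{eq:C}
\end{align}
\caption{Roadmap. As in \cite{CDKPT}, the name of a problem stands for its approximation factor. HierCorrClust is Hierarchical Correlation Clustering, to which $L_1$-fitting of distances reduces.}\label{fig:roadmap}
\end{figure}

\subsubsection{Homoplasy}
A small vertex cover of the crossing pairs leaves a laminar family $G$ of characters. This first step is standard; see \cite{DS86,ABMS12}. The difficulty is that we cannot insist that every character of $G$ changes only once. An optimal tree may change one of them twice because that saves a change in many other characters, and we do not know which ones it treats in this way.

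Our algorithm never decides this. It lays down one change of each character of $G$, along disjoint paths that we call \emph{strands}. Each strand starts at a species and keeps all other characters of that species fixed. The strands cost exactly $w(G)$, which every tree must pay. We then join them by a minimum spanning tree, in which any character may change again. If the strands are chosen by random descent in $G$, then each edge of an optimal tree is charged only a constant number of times in expectation, and edges of single-change characters of $G$ are not charged at all. So the factor $2$ of the spanning tree heuristic is lost only on a quantity of the order of the homoplasy.

Copying labels upwards from descendants is the \emph{lifting} technique of Wang, Jiang and Lawler \cite{WJL96}, and we derandomize it with a variant of the uniform lifting of Wang and Gusfield \cite{WG97}. In those papers the tree is given and the guarantee concerns the total length. Here the lifted paths serve as free terminals for a Steiner tree whose shape is still to be found.

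\subsubsection{Flips}
We use an LP to mark a set of entries that meets every occurrence of the $3\times2$ pattern that witnesses a crossing. Correcting only marked entries need not give a perfect phylogeny. Our main structural result, Theorem~\ref{thm:local}, says that there is nevertheless a tree in which each character has at most $13$ times as many errors as it has marks. The tree is built greedily from small sets to large sets.

Letting an LP identify the reliable data and then building a hierarchy bottom-up is the plan of \cite{CDKPT}. Their input consists of partitions arranged in levels. Ours has no levels, and the weights of the sets are arbitrary, so the error of a set must be paid for by its own marks.

\subsection{Organization of the paper}
Sections~\ref{sec:defs}--\ref{sec:homanalysis} contain the definitions, the algorithm and the analysis for homoplasy. Sections~\ref{sec:flipalg} and~\ref{sec:flipanalysis} do the same for flips. Section~\ref{sec:hcc} treats distances, Section~\ref{sec:apx} proves APX-hardness, and Section~\ref{sec:conclusion} concludes.

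\section{Definitions for Minimum Homoplasy}\label{sec:defs}

Fix a species $r$. Complementing a character does not change its parsimony length, so we assume that $r\notin S_c$ for all $c$. We merge equal characters and add their weights. Thus the sets $S_c$ are nonempty and distinct.

A \emph{label} is a subset of $\calC$, and the distance between two labels is $d(x,y)=w(x\sd y)$. Species $i$ has the label $x_i=\{c: i\in S_c\}$. In particular $x_r=\emptyset$.

\begin{definition}
A \emph{labeled tree} is a tree with a label on each node, in which every species $i$ is assigned to a node with label $x_i$. The length of an edge is the distance between the labels of its ends. An edge \emph{changes} $c$ if exactly one of these labels contains $c$.
\end{definition}

Every tree $T$ with leaf set $S$ has a labeling of total length $\sum_c w_c\ell_T(c)$, obtained by coloring each character optimally. Conversely, given a labeled tree, we can hang each species as a new leaf from its node and repeatedly delete all other leaves. This gives a tree $T$ for which $\sum_c w_c\ell_T(c)$ is at most the length of the labeled tree. So if $q$ is the least homoplasy, the shortest labeled tree has length $w(\calC)+q$. Our task is to find one of length at most $w(\calC)+20q$.

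\section{Constant approximation algorithm for Minimum Homoplasy}\label{sec:homalg}

The algorithm has three parts, which are put together in Algorithm~\ref{alg:hom}.

\subsection{Setting aside crossing characters}
We use the vertex cover algorithm of Bar-Yehuda and Even \cite{BE81}. Give each character a residual weight, initially $w_c$. For each pair of characters whose sets cross, in turn, subtract the smaller of the two residual weights from both. Let $B$ be the set of characters that end with residual weight zero, and let $G=\calC\setminus B$. Every crossing pair has a member in $B$, so the sets $S_c$ with $c\in G$ form a laminar family.

\subsection{Representatives and strands}
Add all singletons to this family. A set of the family with at least two elements is partitioned by its maximal proper subsets in the family, which we call its children. There are at least two of them. We fix two and name them child $0$ and child $1$. For $c\in G$, let $\depth(c)$ be the number of $c'\in G$ with $S_{c'}\supsetneq S_c$.

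Let $s=\lceil\log_2(8n)\rceil$ and $\eta=n2^{-s}\le1/8$. A \emph{seed} is a string $\sigma=(\sigma_0,\dots,\sigma_{s-1})\in\{0,1\}^s$. Given a seed, the \emph{representative} $\rho(c)\in S_c$ of $c\in G$ is found by descending from $S_c$. From a non-singleton set of depth $t$ we go to child $\sigma_{t\bmod s}$, and when we reach a singleton we return its element.

If $c,c'\in G$ and $\rho(c)\in S_{c'}\subseteq S_c$, then the descent from $S_c$ passes through $S_{c'}$, and so $\rho(c')=\rho(c)$. Hence the characters represented by a species $i$ form a chain $S_{c_1}\subsetneq\dots\subsetneq S_{c_k}$, which consists of the $k$ smallest characters of $G$ that contain $i$. The \emph{strand} of $i$ is a path with labels
\[
x_i,\quad x_i\setminus\{c_1\},\quad x_i\setminus\{c_1,c_2\},\quad\dots,\quad x_i\setminus\{c_1,\dots,c_k\}.
\]
If $k=0$, it is a single node. We assign $i$ to the first node. Different strands have different nodes, even where labels coincide. For each $c\in G$, the strand of $\rho(c)$ has a node with label
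\begin{equation}\label{eq:yc}
y_c=x_{\rho(c)}\setminus\{c'\in G: S_{c'}\subseteq S_c\}.
\end{equation}
Each character of $G$ is changed by exactly one strand edge, so the strands have total length $w(G)$.

\subsection{Joining the strands}
The distance between two strands is the least distance between a label of one and a label of the other. We compute a minimum spanning tree of the $n$ strands under these distances, and realize each of its edges between a closest pair of nodes. The result is a labeled tree.

\begin{algorithm}[H]
\caption{Minimum Homoplasy}\label{alg:hom}
\begin{algorithmic}[1]
\State Compute $B$ and $G=\calC\setminus B$
\For{each seed $\sigma\in\{0,1\}^s$}
  \State Compute the representatives and the strands
  \State Join the strands by a minimum spanning tree
\EndFor
\State \Return the shortest labeled tree found
\end{algorithmic}
\end{algorithm}

There are at most $16n$ seeds, so the running time is polynomial.

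\section{Analysis of the Minimum Homoplasy algorithm}\label{sec:homanalysis}

We bound the expected length for a uniformly random seed. The best seed does at least as well.

\subsection{Terminology}
Let $T^*$ be a shortest labeled tree whose leaves are the species. Subdivide its edges so that each changes at most one character, and root it at $r$. Let $k_c\ge1$ be the number of edges that change $c$. Then $q=\sum_c w_c(k_c-1)$. Put
\[
B^*=\{c:k_c\ge2\}\qquad\text{and}\qquad H=G\setminus B^*.
\]
If $k_c=1$, then a node has $c$ in its label exactly when it lies below the edge that changes $c$. In particular, the species below this edge are those of $S_c$. For $c\in H$ we call this edge the \emph{$H$-edge} of $c$, and we write $a_c$ for its upper end and also for the label of that end. All other edges of $T^*$ are \emph{ordinary}. Their total length is
\begin{equation}\label{eq:N}
N=\sum_{c\notin H}w_ck_c=q+w(B)+w(B^*\setminus B).
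\end{equation}

\subsection{Results on the first two steps}

\begin{lemma}\label{lem:cover}
$w(B\setminus B^*)\le w(B^*)\le q$.
\end{lemma}
\begin{proof}
The second inequality follows from the definition of $B^*$. The sets of two characters outside $B^*$ are leaf sets of subtrees of $T^*$, so they do not cross. Hence every subtraction step involves at least one character in $B^*$ and at most one outside it. The total subtracted outside $B^*$ is therefore at most the total subtracted inside $B^*$. The former is at least $w(B\setminus B^*)$ and the latter is at most $w(B^*)$.
\end{proof}

\begin{lemma}\label{lem:rep}
Fix $c'\in G$. The expected number of $c\in G$ with $\rho(c)\in S_{c'}\subsetneq S_c$ is at most $1+\eta$.
\end{lemma}
\begin{proof}
The characters $c\in G$ with $S_c\supsetneq S_{c'}$ form a chain, so there is at most one for each value of $k=\depth(c')-\depth(c)$, and $1\le k<n$. To reach $S_{c'}$, the descent from $S_c$ must take a prescribed child at each of $k$ consecutive depths. Either this is impossible, or it prescribes $\min\{k,s\}$ bits of the seed. The expectation is thus at most $\sum_{k=1}^{n-1}2^{-\min\{k,s\}}\le1+n2^{-s}$.
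\end{proof}

\subsection{Connecting the strands}

For the analysis we build a graph $J$. Start with $T^*$ and the strands, and identify the leaf $i$ of $T^*$ with the first node of the strand of $i$. Delete all $H$-edges. For each $c\in H$, add an edge from $a_c$ to the strand node $y_c$ of \eqref{eq:yc}. We call it the \emph{link} of $c$.

\begin{lemma}\label{lem:connected}
The graph $J$ is connected.
\end{lemma}
\begin{proof}
We show by induction from the leaves that every node of $T^*$ is connected in $J$ to all its descendants. Consider a node and one of its children. If the edge between them is ordinary, it belongs to $J$. Otherwise it is the $H$-edge of some $c$, and the node is $a_c$. The link of $c$ and the strand of $\rho(c)$ connect $a_c$ to the leaf $\rho(c)$. Since $\rho(c)\in S_c$, this leaf lies below the $H$-edge, and by induction it is connected to the child. Finally, every strand contains a leaf of $T^*$.
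\end{proof}

The next lemma is the heart of the proof. A link may stand in for a path with many $H$-edges, but it pays for none of them.

\begin{lemma}\label{lem:links}
The expected total length of the links is at most $(2+\eta)N+(1+\eta)\,w(B^*\setminus B)$.
\end{lemma}
\begin{proof}
Fix $c\in H$. We first show that $a_c$ and $y_c$ agree on every $j\in H$.

We have $j\in a_c$ exactly when the $H$-edge of $j$ lies strictly above that of $c$. This implies $S_j\supsetneq S_c$, because distinct characters have distinct sets. Conversely, suppose $S_j\supsetneq S_c$. Both edges lie on the path from the root to any species of $S_c$, and the edge of $j$ must be the higher one. So $j\in a_c$ if and only if $S_j\supsetneq S_c$. By \eqref{eq:yc}, we have $j\in y_c$ exactly when $\rho(c)\in S_j$ and $S_j\not\subseteq S_c$. Since $G$ is laminar and $\rho(c)\in S_c$, this too is equivalent to $S_j\supsetneq S_c$.

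Now let $j\notin H$, and compare both labels with $x_{\rho(c)}$. If $a_c$ and $x_{\rho(c)}$ differ in $j$, then an ordinary edge on the path of $T^*$ from $a_c$ to $\rho(c)$ changes $j$. If $y_c$ and $x_{\rho(c)}$ differ in $j$, then $j\in G\setminus H=B^*\setminus B$ and $\rho(c)\in S_j\subsetneq S_c$. Writing $N_c$ for the length of the ordinary edges on that path, we get
\begin{equation}\label{eq:link}
d(a_c,y_c)\le N_c+w\bigl(\{j\in B^*\setminus B:\rho(c)\in S_j\subsetneq S_c\}\bigr).
\end{equation}

Sum \eqref{eq:link} over $c\in H$. By Lemma~\ref{lem:rep}, each $j\in B^*\setminus B$ is counted in the second term at most $1+\eta$ times in expectation. An ordinary edge $f$ is counted in $N_c$ only if the $H$-edge of $c$ is above $f$ and $\rho(c)$ is below $f$. If no $H$-edge is above $f$, this never happens. Otherwise let $c'$ be the character of the lowest $H$-edge above $f$. Then $f$ is counted only for $c=c'$ and for those $c$ with $\rho(c)\in S_{c'}\subsetneq S_c$. By Lemma~\ref{lem:rep} this happens at most $2+\eta$ times in expectation.
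\end{proof}

\subsection{Approximation factor}

\begin{proof}[Proof of Theorem~\ref{thm:hom}]
Let $\Lambda$ be the total length of the ordinary edges and the links. Contract each strand of $J$ to a single node. By Lemma~\ref{lem:connected} the result has a spanning tree, of length at most $\Lambda$. Take a closed walk that uses each edge of this tree twice, and cut it at every visit to a strand. Each piece corresponds to a walk in $J$ between two strand nodes. By the triangle inequality it is at least as long as the distance between their strands. Together the pieces connect all strands, so the minimum spanning tree of the algorithm has length at most $2\Lambda$.

The labeled tree therefore has length at most $w(G)+2\Lambda=w(\calC)+2\Lambda-w(B)$. By Lemma~\ref{lem:links}, \eqref{eq:N} and Lemma~\ref{lem:cover}, in this order,
\begin{align*}
\mathbb E[2\Lambda]-w(B)
&\le(6+2\eta)N+(2+2\eta)\,w(B^*\setminus B)-w(B)\\
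&=(6+2\eta)\,q+(5+2\eta)\,w(B)+(8+4\eta)\,w(B^*\setminus B)\\
&\le(6+2\eta)\,q+(5+2\eta)\,w(B\setminus B^*)+(8+4\eta)\,w(B^*)\\
&\le(19+8\eta)\,q\le20q.
\end{align*}
This is \eqref{eq:A} in Figure~\ref{fig:roadmap}.
\end{proof}

\subsection{Characters with more states}

\begin{corollary}\label{cor:wagner}
Consider finitely many rational points in $\mathbb R^D$, where $D$ is part of the input. Let $W$ be the sum of the side lengths of their bounding box, and let $W+q$ be the length of their shortest Steiner tree in the $\ell_1$ metric. A Steiner tree of length at most $W+20q$ can be found in deterministic polynomial time.
\end{corollary}
\begin{proof}
For each coordinate and each two consecutive values $a<b$ that the points take in it, create a character of weight $b-a$. It consists of the points with value at least $b$. The total weight is $W$.

Given a Steiner tree, label its nodes by comparing the coordinate with a uniformly random threshold in $(a,b)$, for each character. The expected length of this labeled tree is at most the length of the Steiner tree. So the least homoplasy is at most $q$, and Theorem~\ref{thm:hom} gives a labeled tree of length at most $W+20q$.

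Map a label to the point whose value in each coordinate is the least input value plus the weight of the label's characters from that coordinate. This map sends each species to its point and does not increase distances.
\end{proof}

\begin{remark}
Suppose that some characters have $r_c\ge3$ unordered states, as at a few sites of a DNA alignment. Their homoplasy is the number of changes beyond $r_c-1$. Let $W_3=\sum w_c(r_c-1)$, summed over these characters. Keep them outside $G$, so that they are constant on every strand, and define $B$ and $B^*$ from the binary characters only. The proofs above use nothing about the characters outside $G$ beyond the triangle inequality. Both $N$ and the lower bound $w(\calC)$ gain the term $W_3$. The homoplasy of the output is thus at most $20q+(5+2\eta)W_3\le 20q+6W_3$.
\end{remark}

\section{Constant approximation algorithm for Minimum Flips}\label{sec:flipalg}

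We return to the input as given, without the normalization of Section~\ref{sec:defs}. Every laminar family of subsets of $S$ is contained in the clades of a rooted tree. So it suffices to find a laminar family $(L_c)_{c\in\calC}$ for which the numbers $|S_c\sd L_c|$ are small.

\subsection{LP definitions}

\begin{definition}
A \emph{conflict} consists of two characters $c,c'$ and three species
\[
i\in S_c\cap S_{c'},\qquad j\in S_c\setminus S_{c'},\qquad k\in S_{c'}\setminus S_c.
\]
Its \emph{entries} are the six pairs in $\{c,c'\}\times\{i,j,k\}$. A \emph{marking} is a choice of sets $M_c\subseteq S$ such that every conflict has an entry $(c,i)$ with $i\in M_c$. Such an entry is called \emph{marked}.
\end{definition}

The LP has a variable $z_{c,i}\ge0$ for every entry of the table. It minimizes $\sum_c w_c\sum_i z_{c,i}$ subject to
\begin{equation}\label{eq:lp}
\text{the six variables of each conflict sum to at least }1.
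\end{equation}
If $(L_c)$ is laminar, then the sets $S_c\sd L_c$ form a marking, since a conflict with no flipped entry would make two of the $L_c$ cross. So the LP is a relaxation of Minimum Flips. Conversely, if $z$ satisfies \eqref{eq:lp}, then $M_c=\{i:z_{c,i}\ge1/6\}$ is a marking, and
\begin{equation}\label{eq:round}
|M_c|\le6\sum_iz_{c,i}\qquad\text{for every }c.
\end{equation}

\subsection{From a marking to a tree}

\begin{theorem}\label{thm:local}
Given a marking $(M_c)$, we can find in polynomial time a laminar family $(L_c)$ with $|S_c\sd L_c|\le13|M_c|$ for every character $c$.
\end{theorem}

Treating the marked entries as unknown, we define the species that certainly have $c$ and those that possibly have it:
\[
P_c=S_c\setminus M_c,\qquad U_c=S_c\cup M_c.
\]
Note that $U_c\setminus P_c=M_c$. Because every conflict has a marked entry, any two characters satisfy
\begin{equation}\label{eq:three}
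P_c\cap P_{c'}=\emptyset\qquad\text{or}\qquad P_c\subseteq U_{c'}\qquad\text{or}\qquad P_{c'}\subseteq U_c.
\end{equation}
We call $c$ \emph{active} if $|M_c|<|U_c|/3$. Algorithm~\ref{alg:flip} maintains a partition of $S$ into \emph{blocks}, and each active character merges some of them.

\begin{algorithm}[H]
\caption{Merge-Blocks}\label{alg:flip}
\begin{algorithmic}[1]
\State Set $L_c\gets\emptyset$ for every character that is not active
\State Let the blocks be the singletons of $S$
\For{each active $c$, in nondecreasing order of $|U_c|$}
  \State Let $L_c$ be the union of the current blocks $K$ with $|K\cap P_c|\ge\frac23|K|$
  \State If $L_c\neq\emptyset$, replace these blocks by the single block $L_c$
\EndFor
\State \Return $(L_c)_{c\in\calC}$
\end{algorithmic}
\end{algorithm}

Blocks are only ever merged, so the output is laminar. The algorithm does not look at the weights.

\section{Analysis of the Minimum Flips algorithm}\label{sec:flipanalysis}

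If $c$ is not active, then $|S_c\sd L_c|\le|U_c|\le3|M_c|$. For the rest of the analysis we fix an active character $c$. An \emph{earlier} character is an active one that is processed before $c$.

\subsection{Earlier characters that do not fit inside $c$}

An earlier character may meet $P_c$ and still reach outside $U_c$. We collect all species that are reached in this way:
\[
X=\bigcup\,\{P_{c'}\setminus U_c:\ c'\text{ is earlier and }P_{c'}\cap P_c\ne\emptyset\}.
\]
Although there may be many such characters, their union is small.

\begin{lemma}\label{lem:X}
$|X|\le2|M_c|$.
\end{lemma}
\begin{proof}
For each $i\in X$, choose an earlier character $c_i$ with $i\in P_{c_i}\setminus U_c$ and $P_{c_i}\cap P_c\neq\emptyset$. Two of the alternatives in \eqref{eq:three} fail for $c$ and $c_i$, so $P_c\subseteq U_{c_i}$. Since $|U_{c_i}|\le|U_c|$, it follows that
\begin{equation}\label{eq:stick}
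|U_{c_i}\setminus U_c|\le|U_c\setminus U_{c_i}|\le|M_c|.
\end{equation}
Since both characters are active, it also follows that
\[
|P_c\setminus P_{c_i}|\le|M_{c_i}|<\tfrac13|U_{c_i}|\le\tfrac13|U_c|<\tfrac12|P_c|.
\]
Thus each $P_{c_i}$ contains more than half of $P_c$, and any two of these sets intersect. By \eqref{eq:three}, for all $i,j\in X$ we have $i\in U_{c_j}$ or $j\in U_{c_i}$. This is also true when $c_i=c_j$.

Now count the ordered pairs $(i,j)\in X^2$ with $i\in U_{c_j}$. We have just seen that there are at least $|X|^2/2$ of them. As $X$ is disjoint from $U_c$, inequality \eqref{eq:stick} shows that there are at most $|X|\,|M_c|$.
\end{proof}

\subsection{An invariant for blocks}

Call a species \emph{positive} if it is in $P_c$, \emph{free} if it is in $M_c\cup X$, and \emph{negative} otherwise. For a set $K$, let $p(K)$, $f(K)$ and $g(K)$ be its numbers of positive, free and negative species. By Lemma~\ref{lem:X},
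\begin{equation}\label{eq:free}
f(S)\le3|M_c|.
\end{equation}
By the definition of $X$, for every earlier $c'$ the set $P_{c'}$ has no positive species or has no negative species.

A block may be the result of a long sequence of merges, each of which brings in some species that do not belong. The next lemma shows that these mistakes do not accumulate.

\begin{lemma}\label{lem:block}
Every block $K$ that exists at some time before $c$ is processed satisfies
\[
\min\{p(K),g(K)\}\le f(K).
\]
\end{lemma}
\begin{proof}
We use induction on the time of creation. For a singleton the minimum is zero. Any other block is $L_{c'}$ for an earlier $c'$, and it is a disjoint union of older blocks $K'$ with $|K'\cap P_{c'}|\ge\frac23|K'|$.

Suppose that $P_{c'}$ has no negative species. Then each of these blocks has $g(K')\le|K'|/3$, that is,
\[
2g(K')\le p(K')+f(K').
\]
By induction, either $g(K')\le f(K')$ or $p(K')\le f(K')$. In the second case the displayed inequality gives $g(K')\le f(K')$ as well. Summing over the blocks $K'$ gives $g(L_{c'})\le f(L_{c'})$.

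If instead $P_{c'}$ has no positive species, the same argument with $p$ and $g$ exchanged gives $p(L_{c'})\le f(L_{c'})$.
\end{proof}

\subsection{Approximation factor}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
Consider the blocks just before $c$ is processed. They partition $S$, and we bound the error of $L_c$ in each block $K$.

If $K\subseteq L_c$, then $p(K)\ge2(g(K)+f(K))$. In particular $p(K)>f(K)$, so $g(K)\le f(K)$ by Lemma~\ref{lem:block}. The errors in $K$ are the species of $K\setminus S_c$. None of them is positive, so there are at most $g(K)+f(K)\le2f(K)$.

Otherwise $K$ is disjoint from $L_c$ and $p(K)<2(g(K)+f(K))$. Both alternatives of Lemma~\ref{lem:block} then give $p(K)\le4f(K)$. The errors in $K$ are the species of $K\cap S_c$, and there are at most $4f(K)+|K\cap M_c|$.

Summing over the blocks and using \eqref{eq:free}, we get $|S_c\sd L_c|\le4f(S)+|M_c|\le13|M_c|$.
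\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:flip}]
By \eqref{eq:round} and Theorem~\ref{thm:local}, any $z\ge0$ satisfying \eqref{eq:lp} yields a tree $T$ with $e_T(S_c)\le78\sum_iz_{c,i}$ for all $c$. An optimal LP solution gives the first claim, which is \eqref{eq:B} in Figure~\ref{fig:roadmap}. It also shows that the LP has integrality gap at most $78$. For the second claim, add the constraints $\sum_iz_{c,i}\le b_c$. If some tree meets all budgets, then the LP remains feasible.
\end{proof}

\begin{remark}
In the unrooted version, the ancestral states are unknown, and $S_c$ is compared with both sides of every edge and with $\emptyset$ and $S$. For each species $r$, complement the characters that contain $r$, solve the rooted problem on $S\setminus\{r\}$, and attach $r$ at the root. The best of these trees is a $156$-approximation. Indeed, let an optimal unrooted tree fit $S_c$ by a set $L_c$ with $e_c$ errors. When we root it at $r\notin S_c\sd L_c$, the character still has at most $e_c$ errors. For the other $e_c$ choices of $r$ it has at most $n$. So the average over $r$ of the rooted optimum is at most twice the unrooted optimum.
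\end{remark}

\section{From fitting distances to Minimum Flips}\label{sec:hcc}

For a partition $R$ of $S$, let $\calE(R)$ be the set of pairs that lie in a common part. In \emph{Hierarchical Correlation Clustering} we are given weights $\delta^{(t)}>0$ and edge sets $E^{(t)}\subseteq\binom S2$ for $t=1,\dots,\ell$. We seek partitions $R^{(1)},\dots,R^{(\ell)}$, each refining the next, that minimize $\sum_t\delta^{(t)}|E^{(t)}\sd\calE(R^{(t)})|$. A $\beta$-approximation for this problem gives a $\beta$-approximation for $L_1$-fitting ultrametrics and a $(3+o(1))\beta$-approximation for $L_1$-fitting tree metrics \cite[Sections~7 and~8]{CDKPT}. So the following theorem, which is \eqref{eq:C} in Figure~\ref{fig:roadmap}, recovers the main result of \cite{CDKPT}.

\begin{theorem}
An $\alpha$-approximation for Minimum Flips gives a $(3\alpha+4)$-approximation for Hierarchical Correlation Clustering.
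\end{theorem}
\begin{proof}
For each level $t$ and species $i$, create a character of weight $\delta^{(t)}$ consisting of $i$ and its neighbors in $E^{(t)}$. Let $T$ be an $\alpha$-approximate tree for these characters. We return the cheapest hierarchy whose parts are clades of $T$. Such a hierarchy is described by giving each internal node the first level, in $\{1,\dots,\ell+1\}$, at which its clade lies within one part. These levels must not decrease towards the root, and the cost of a pair depends only on the level of its lowest common ancestor. So the cheapest hierarchy can be found by dynamic programming.

Let $Q^{(1)},\dots,Q^{(\ell)}$ be an optimal hierarchy, of cost $\OPT$. Its parts are laminar. Fitting the character of $(t,i)$ by the part of $Q^{(t)}$ that contains $i$ costs $2\,\OPT$ in total. Hence $T$ costs at most $2\alpha\,\OPT$, and by the triangle inequality
\begin{equation}\label{eq:parts}
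\sum_t\delta^{(t)}\sum_{A\in Q^{(t)}}|A|\,e_T(A)\le2(\alpha+1)\,\OPT.
\end{equation}

\emph{One level.} For each $A\in Q^{(t)}$ with $e_T(A)<|A|/2$, choose a closest clade $L_A$. Let $R$ consist of the maximal chosen clades and of singletons for the remaining species. If no clade was chosen for $A$, then $A$ has at most $|A|^2/2\le|A|\,e_T(A)$ pairs. Otherwise $R$ separates at most $|A|\,|A\setminus L_A|$ pairs of $A$. A pair joined by $R$ but not by $Q^{(t)}$ lies in some $L_A$ and has an end outside $A$. There are at most $|L_A|\,|L_A\setminus A|\le\frac32|A|\,|L_A\setminus A|$ such pairs for each $A$. Thus
\begin{equation}\label{eq:level}
|\calE(R)\sd\calE(Q^{(t)})|\le\tfrac32\sum_{A\in Q^{(t)}}|A|\,e_T(A).
\end{equation}

\emph{Nesting the levels.} A partition $R$ into clades corresponds to a set $Z$ of internal nodes that is closed under taking internal descendants. The left side of \eqref{eq:level} equals $|\calE(Q^{(t)})|+\gamma_t(Z)$, where $\gamma_t(Z)=\sum_{v\in Z}\gamma_t(v)$. Here $\gamma_t(v)$ counts the pairs with lowest common ancestor $v$, with sign $-1$ if they are in $\calE(Q^{(t)})$ and $+1$ if not. Since $Q^{(t)}$ refines $Q^{(t+1)}$, we have $\gamma_{t+1}(v)\le\gamma_t(v)$. If the closed sets $Z$ and $Z'$ minimize $\gamma_t$ and $\gamma_{t+1}$ respectively, then
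\[
\gamma_{t+1}(Z\cup Z')-\gamma_{t+1}(Z')=\gamma_{t+1}(Z\setminus Z')\le\gamma_t(Z\setminus Z')=\gamma_t(Z)-\gamma_t(Z\cap Z')\le0.
\]
So $Z\cup Z'$ also minimizes $\gamma_{t+1}$. We can therefore choose nested minimizers. They form a hierarchy of clades that satisfies \eqref{eq:level} at every level. By \eqref{eq:parts} and the triangle inequality, its cost is at most $\OPT+3(\alpha+1)\,\OPT$.
\end{proof}

\section{APX-hardness}\label{sec:apx}

We reduce from vertex cover in cubic graphs, which is APX-hard \cite{AK00}. Let $\Gamma=(V,E)$ be cubic, and let $\vc(\Gamma)$ be the size of its smallest vertex cover. Then $|E|=3|V|/2$ and $\vc(\Gamma)\ge|V|/2$. So it suffices to build instances whose optimum is $\vc(\Gamma)$ plus a fixed multiple of $|V|$. All weights are $1$.

\subsection{Minimum Homoplasy}
Here the result follows from the known hardness of Steiner trees in the Hamming metric \cite{DJS86,Tre00}. We recall the short argument, which is that of Day, Johnson and Sankoff \cite{DJS86}.

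\begin{theorem}
Minimum Homoplasy is APX-hard.
\end{theorem}
\begin{proof}
Subdivide every edge of $\Gamma$ twice. This gives a triangle-free graph $\Gamma'=(V',E')$ with $|V'|=4|V|$, $|E'|=3|E|$ and $\vc(\Gamma')=\vc(\Gamma)+|E|$. The characters are the vertices of $\Gamma'$. The species have the labels $\emptyset$ and $\{u,v\}$ for $uv\in E'$.

Joining $\emptyset$ to the singletons of a smallest vertex cover, and these to the edges, gives length $|E'|+\vc(\Gamma')$. Conversely, a labeled tree yields a connected subgraph of the hypercube that contains all species and is no longer. In it, each species $\{u,v\}$ has a neighbor of size $1$ or $3$. Since $\Gamma'$ is triangle-free, the edges adjacent to any one such neighbor share a vertex. So there are at least $\vc(\Gamma')$ nodes besides the $|E'|+1$ species, and the length is at least $|E'|+\vc(\Gamma')$. The least homoplasy is thus $|E'|+\vc(\Gamma')-|V'|=2|V|+\vc(\Gamma)$.
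\end{proof}

\subsection{Minimum Flips}

\begin{theorem}
Minimum Flips is APX-hard.
\end{theorem}
\begin{proof}
The species are the edges of $\Gamma$. Each vertex $v$ is a character, and $S_v$ consists of the three edges at $v$. A singleton clade fits $S_v$ with two flips. Call $v$ \emph{cheap} in a solution if its closest clade $L_v$ needs fewer. Then $L_v$ is $S_v$, a $2$-element subset of it, or a $4$-element superset of it.

We first eliminate the supersets from the laminar family of cheap clades. Let $L_v=S_v\cup\{f\}$, and let $u\neq v$ be cheap with $L_u\cap L_v\ne\emptyset$. Then $L_u\subseteq L_v$. As $|S_u\cap L_v|\le2$, we must have $L_u=\{e,f\}$ with $e\in S_v$. All such pairs contain $f$, so by laminarity there is at most one. Replace $L_v$ by two elements of $S_v$ that avoid this pair. The cost is unchanged and the family stays laminar.

Now $L_v\subseteq S_v$ and $|L_v|\ge2$ for all cheap $v$. Two of these sets share at most one element, so by laminarity they are disjoint. Conversely, any disjoint sets $L_v\subseteq S_v$ are clades of a tree. The optimum is therefore $2|V|$ minus the maximum of $\sum_v\max\{|L_v|-1,0\}$ over disjoint sets $L_v\subseteq S_v$. We may assume that every edge is in some $L_v$. The sum then equals $|E|$ minus the number of nonempty sets. Their vertices form a vertex cover, and a smallest cover can be attained. So the optimum is $2|V|-|E|+\vc(\Gamma)=|V|/2+\vc(\Gamma)$.
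\end{proof}

\section{Conclusion}\label{sec:conclusion}

For binary characters, the error of the best tree can be approximated within a constant factor, whether it is measured in repeated changes or in wrong entries. In particular, maximum parsimony can be approximated with a loss that is linear in the homoplasy. Together with APX-hardness, this determines the approximability of both problems up to the value of the constant.

Three questions seem natural. First, does Theorem~\ref{thm:hom} hold for any fixed number of unordered states, in particular for four, without the additive term $W_3$? Second, we have treated the two kinds of error separately. Is there a constant factor when both are allowed, at an arbitrary ratio of prices? Third, Theorem~\ref{thm:local} turns local consistency into a global fit, one character at a time. It would be interesting to know which other structures allow this, beginning with the consecutive-ones matrices used in seriation.

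\end{document}
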